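\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\MaxSP}{\mathrm{MaxSP}}
\newcommand{\MinSP}{\mathrm{MinSP}}

\title{Maximum Inner Product in Fixed Dimension:\\ Beyond the Exponent $2-\Theta(1/d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximum Inner Product is complete for the optimization class $\MaxSP$ (Bringmann, Cassis, Fischer, K\"unnemann, APPROX 2021). We study it for $n$ integer vectors of a fixed dimension $d$, where it also captures exact nearest neighbors, diameter and Euclidean minimum spanning trees. The best known running times for these problems have had the form $n^{2-\Theta(1/d)}$ since the early 1990s.

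We replace the saving $\Theta(1/d)$ by $1/d^{o(1)}$. We give the following deterministic algorithms, where $\eta>0$ is arbitrary and $c=c(\eta)>0$:
\begin{itemize}
\item Hopcroft's problem on $B$-bit integers, including its counting version, can be solved in time $n^{2-c/d^\eta}\poly(B)$.
\item For coordinates of absolute value at most $n^\lambda$, Maximum Inner Product can be solved exactly in time $O(n^{2-c/(\lambda d)^\eta})$. So can bichromatic nearest and farthest neighbors, Euclidean minimum spanning trees, and offline range counting for halfspaces and balls.
\item As a by-product, any fixed power of $\log m$ can be shaved off the baseline running time of every $\MaxSP$ and $\MinSP$ problem of size $m$.
\end{itemize}
The algorithms do not partition space. They encode large integers in number fields of bounded root discriminant, and then multiply matrices that have low rank modulo different primes.
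\end{abstract}

\section{Introduction}
Given two lists of $n$ vectors, the Maximum Inner Product problem asks for a pair, one vector from each list, whose inner product is largest. Bringmann, Cassis, Fischer and K\"unnemann~\cite{BCFK} showed that its Boolean version is complete for $\MaxSP$, a class of polynomial-time optimization problems defined by first-order counting formulas. A faster algorithm for this one problem is therefore inherited by the whole class. The version with integer coordinates plays a similar role in geometry, since squared Euclidean distances are inner products in two more dimensions.

In both settings one wants to know how much can be saved over quadratic time, and how quickly the saving decays with the dimension. This paper is mainly about the geometric setting, where the known rate of decay has not changed for more than thirty years.

\paragraph{Previous Algorithms in Fixed Dimension}
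Yao~\cite{Yao} gave subquadratic algorithms for nearest neighbors and minimum spanning trees in every fixed dimension. Cuttings and simplicial partitions later brought the running times to $n^{2-\Theta(1/d)}$~\cite{AESW,Chazelle,Mat92,Mat93}. For Hopcroft's problem of detecting an incidence between points and hyperplanes in $\mathbb R^d$, the bound is $O(n^{2-2/(d+1)})$~\cite{CZ}. To our knowledge, no saving of larger order than $1/d$ was known for these problems, even on integers with $O(\log n)$ bits. Conditional lower bounds~\cite{Wil18,Chen,SXY} exclude a fixed saving when $d$ grows with $n$, but do not determine the rate.

For Boolean vectors of dimension $c\log n$, the polynomial method saves $1/O(\log c)$ for Orthogonal Vectors~\cite{AWY,CW16} and $1/\widetilde O(\sqrt c)$ for Maximum Inner Product~\cite{ACW}. These algorithms rely on the entries being small. Is a saving of order $1/d$ the price of large entries?

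\paragraph{Recent Algebraic Algorithms}
In 2026, new algebraic identities refuted the 3SUM and APSP hypotheses~\cite{AV} and the Hyperclique hypothesis~\cite{Fischer,ALPPW,CIMY}. These works did not improve the inner product problems above. We use identities of the same kind to answer our question in the negative.

\paragraph{Integer Inner Products}
The input to both of our problems consists of vectors $x_1,\dots,x_n$ and $y_1,\dots,y_n$ in $\Z^d$. We ask for one answer per vector $x_i$.

\begin{problem}[Hopcroft Counting]
For every $i$, count the indices $j$ with $\ip{x_i}{y_j}=0$.
\end{problem}

\begin{problem}[Integer Maximum Inner Product]
For every $i$, find an index $j$ maximizing $\ip{x_i}{y_j}$.
\end{problem}

\subsection{Our Results}
All algorithms in this paper are deterministic and exact. The first one allows coordinates of any length.

\begin{theorem}[Hopcroft's Problem]\label{thm:hop}
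For every $\eta>0$ there is $c>0$ such that, in every fixed dimension $d$, Hopcroft Counting on $B$-bit integers can be solved in time $n^{2-c/d^\eta}\cdot\poly(B)$.
\end{theorem}

For inequalities, the bit length enters the exponent in the same mild way as the dimension.

\begin{theorem}[Integer Maximum Inner Product]\label{thm:maxip}
For every $\eta>0$ there is $c>0$ such that the following holds for all fixed $d,\lambda\ge1$. If all coordinates have absolute value at most $n^\lambda$, then Integer Maximum Inner Product can be solved in time $O(n^{2-c/(\lambda d)^\eta})$. In the same time one can count, for every $i$, the indices $j$ with $\ip{x_i}{y_j}>0$.
\end{theorem}

\paragraph{Consequences for Geometry and Optimization}
Standard reductions, given in Appendix~\ref{app:geo}, extend the bound to other problems.

\begin{corollary}\label{cor:geo}
Let $\eta>0$, let $d$ and $\lambda$ be fixed, and let all input numbers be integers of absolute value at most $n^\lambda$. For some $c=c(\eta)>0$, each of the following takes time $O(n^{2-c/(\lambda d)^\eta})$:
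\begin{itemize}
\item finding a nearest and a farthest blue point for each red point, and hence the bichromatic closest pair and the diameter;
\item computing a Euclidean minimum spanning tree;
\item counting the points in each of $n$ given halfspaces or balls.
\end{itemize}
Moreover, let $f$ be a fixed integer polynomial in $k\ge2$ variables. Then $\sum_{t=1}^d f(x_1[t],\dots,x_k[t])$ can be maximized or minimized over $k$ lists of $n$ vectors in time $O(n^{k-c/(\lambda d)^\eta})$, with $c=c(\eta,f)>0$.
\end{corollary}

The last statement is a large-alphabet counterpart of the vector-definable problems of~\cite{BCFK}.

\paragraph{Lower-Order Improvements for MaxSP}
Recall that $\MaxSP_{k,\ell}$ consists of the problems $\max_{x_1,\dots,x_k}\#\{(y_1,\dots,y_\ell):\phi\}$, for quantifier-free $\phi$, on relational structures of size $m$. The class $\MinSP_{k,\ell}$ is its minimization version. Bringmann et al.\ shave a small fixed power of $\log m$ off the baseline $O(m^{k+\ell-1})$, using randomization. Our main lemma, together with their reduction, gives the following by-product.

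\begin{corollary}\label{cor:maxsp}
For all constants $A>0$, $k\ge2$ and $\ell\ge1$, every problem in $\MaxSP_{k,\ell}$ or $\MinSP_{k,\ell}$ can be solved in time $O(m^{k+\ell-1}/\log^A m)$.
\end{corollary}

\paragraph{Limitations}
The saving still tends to zero as $d$ grows, so the Orthogonal Vectors Hypothesis is not refuted. The constant $c(\eta)$ is extremely small, and the new bounds overtake the classical ones only for very large constant $d$. Finally, we use the bits of the input. We do not know whether the same bounds hold on the real RAM.

\section{Preliminaries}
Logarithms are binary, $[n]=\{1,\dots,n\}$, and $\Z_Q=\Z/Q\Z$. We use the word RAM with $O(\log n)$-bit words. Constant factors in running times may depend on the fixed parameters $d,\eta,\lambda$.

\paragraph{Known Results}
Besides the reduction of~\cite{BCFK}, which is needed only for Corollary~\ref{cor:maxsp}, we use three classical results.

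\begin{fact}[Coppersmith~\cite{Cop}; see also~\cite{Wil14}]\label{fact:mm}
If $M'\le M^{0.1}$, then an $M\times M'$ matrix and an $M'\times M$ matrix with $b$-bit integer entries can be multiplied in time $M^2\poly(b,\log M)$.
\end{fact}

\begin{fact}[Golod and Shafarevich~\cite{GS}; see also~\cite{Martinet}]\label{fact:gs}
There is a constant $\rho\ge1$ such that, for every power of two $h\ge2$, there is a totally real number field of degree $h$ and discriminant at most $\rho^h$.
\end{fact}

These fields are the finite layers of the infinite $2$-class field tower of a suitable real quadratic field.

\begin{fact}[Banaszczyk~\cite{Ban}]\label{fact:ban}
For every full-rank lattice in $\mathbb R^h$, the covering radius times the length of a shortest nonzero dual vector is at most $h/2$.
\end{fact}

\paragraph{Arrays that Ignore a Block}
Our arrays are indexed by bit strings. Select some bit positions, and partition their possible values into classes of size $2^t$. An array \emph{ignores a block of $t$ bits} located at these positions if it does not change when their value moves within a class. After a change of coordinates on these positions, the array is simply independent of $t$ of the bits. We store it with one entry per class, which makes it $2^t$ times smaller.

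Blocks are \emph{disjoint} if they are located at disjoint sets of positions. Their coordinate changes can then be made simultaneously. An array that ignores a block also ignores any smaller block inside it. All our coordinate changes are given by small tables or simple formulas, and take polylogarithmic time per index.

\section{Technical Overview}
Consider Hopcroft Counting. Group the pairs $(x_i,y_j)$ into short \emph{strips}, each consisting of one $x_i$ and several $y_j$. For a modulus $P$ that is a small power of $n$, we count in every strip the inner products divisible by $P$. For a good $P$ few of them are nonzero, and the affected strips can be recomputed directly. The counting has four steps.

\begin{enumerate}
\item \emph{Change the modulus.} Using number fields, we write ``$P$ divides $\ip xy$'' as a disjoint union of $P^{O(1)}$ systems of $O(\log P)$ bilinear congruences modulo a constant $Q\le d^4$.
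\item \emph{Split the modulus.} We take $Q$ to be a product of $r$ prime powers, each at most $d^{4/r}$. Modulo a high power of one prime, the $0/1$ matrix recording whether that prime's congruences hold has low rank. The logarithm of the rank is about $d^{4/r}\log d\cdot\log P$. Guessing $x\bmod P$ would cost $d\log P$ bits instead, so this step is the source of the improvement.
\item \emph{Remove the primes one at a time.} We write each low-rank matrix as a short inner product plus a few arrays that ignore large blocks. These pieces are small enough to be written down and split into bits. After that they no longer depend on a characteristic.
\item \emph{Sum the product.} What remains is a sum of products of at most $2r$ arrays that ignore disjoint blocks. This is a lopsided hyperclique count.
\end{enumerate}

One difficulty shapes the whole construction. Step 1 produces more systems than a strip has pairs, so the systems cannot be treated one after another. We must sum over them at almost no cost, in time close to the number of strips.

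Steps 3 and 4 both rest on exchanging parts of the indices. The simplest example is
\[
(x_1(i)+x_2(j))\,(y_1(j)+y_2(i))=x_1(i)y_1(j)+x_2(j)y_2(i)+x_1(i)y_2(i)+x_2(j)y_1(j).
\]
One multiplication yields two useful products, and each of the other two terms ignores an index. The second useful product appears at the transposed position $(j,i)$. It can be moved back at the cost of a symmetric array, which ignores the order of $i$ and $j$. We replace this single transposition by a large group of partial transpositions.

\paragraph{Comparison to Earlier Work}
Step 2 is modulus amplification as in Beigel and Tarui~\cite{BT} and Chan and Williams~\cite{CW16}, with a weak form of Weisman's congruence~\cite{Weisman}. Passing from one prime to the next through exact integer values also goes back to~\cite{BT}. Done directly, it multiplies the degrees of all primes and loses the gain of Step 2.

Alman and Vassilevska Williams~\cite{AV} discovered that entries of a thin matrix product can be obtained from a short inner product and a few shared values. Step 3 is a decomposition of this kind. It uses a different identity, which extends the example above (an instance of Pan's aggregation technique~\cite{Pan}), because we need far fewer arrays than the factor by which each is compressed. Step 4 adapts the swap identity behind the hyperclique algorithms; see~\cite{Fischer} for its history. Those algorithms save a small fixed power of the number of terms, whereas we must save nearly all of the sum.

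Step 1 is in the spirit of Lenstra's number field codes~\cite{Lenstra}. Recursive Chinese remaindering alone, as used by Chen~\cite{Chen} in the opposite direction, would lose a factor $2^{\Theta(\log^* n)}$ in the saving. The greedy choice of $P$ follows~\cite{CL}, and the reduction from inequalities to equations is a variant of the scaling in~\cite{VW}.

\section{The Algorithm}
All our results come from the following lemma. Its essential feature is that $C$ does not depend on $K$: the size of $U$ affects only the admissible range of $g$.

\begin{lemma}[Counting Satisfied Systems]\label{lem:main}
For every $r\ge1$ there is an integer $C=C(r)$, and for all $r,K\ge1$ there is a constant $\tau=\tau(r,K)$, with the following property. Let $N$ be a sufficiently large power of two, and let $d,q\ge2$ and $g$ be integers with
\[
\log\log N\le g\le\frac{\log N}{\tau q\log d}.
\]
Let $Q=q_1\cdots q_r$, where $1<q_a\le q$ is a power of the $a$-th prime. Suppose we are given vectors $x_1,\dots,x_N\in\Z_Q^D$ and affine maps $L_{j,u}\colon\Z_Q^D\to\Z_Q^h$ for $(j,u)\in[N]\times U$, where $|U|\le2^{Kg}$, $1\le h\le Kg$ and $D\le dKg$. Then all $N^2$ numbers
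\[
S(i,j)=\#\{u\in U: L_{j,u}(x_i)=0\}
\]
can be computed in time $N^2\,2^{Cg}$.
\end{lemma}

To apply it to large integers we need an encoding. Fix $d$ and $Q$. An \emph{encoding for range $P$} consists of a map $e\colon\{0,\dots,P-1\}\to\Z_Q^h$ and a bilinear map $\mu\colon\Z_Q^h\times\Z_Q^h\to\Z_Q^h$ such that, for all $a,b\in\{0,\dots,P-1\}^d$, the vector
\[
\sum_{t=1}^d\mu(e(a_t),e(b_t))
\]
determines the integer $\ip ab$. Its \emph{size} is $Q^h$.

\begin{lemma}[Encoding]\label{lem:enc}
Let $d\ge2$ and $2\rho^2d^3<Q\le d^4$. For every $P$ that is sufficiently large in terms of $d$, an encoding for range $P$ of size at most $P^{216}$ can be computed, together with its decoding table, in time $P^{O(1)}$. The exponent is an absolute constant.
\end{lemma}

Section~\ref{sec:cons} derives our results from these two lemmas. Section~\ref{sec:enc} proves Lemma~\ref{lem:enc}, and Sections~\ref{sec:swap} to~\ref{sec:primes} prove Lemma~\ref{lem:main}.

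\subsection{Consequences}\label{sec:cons}

\begin{proof}[Proof of Theorem~\ref{thm:hop}]
Let $r=\lceil8/\eta\rceil$ and $C=C(r)$. Put $K_0=3(C+4)$ and $K=C+1+216K_0$. None of these depends on $d$.

By appending zero coordinates and lowering $c$, we may assume that $d$ exceeds a constant depending on $r$. Let $q_a$ be the least power of the $a$-th prime above $(2\rho^2d^3)^{1/r}$. Then $q_a\le q:=\lfloor d^{4/r}\rfloor$, and $Q=q_1\cdots q_r$ satisfies $2\rho^2d^3<Q\le d^4$. Pad $n$ to a power of two with zero vectors, whose contribution is known. Set
\[
g=\Big\lfloor\frac{\log n}{\tau'q\log d}\Big\rfloor,\qquad \varphi=2^{(C+1)g},\qquad N=n/\varphi,
\]
where $\tau'\ge2\tau(r,K)$ is a sufficiently large constant depending only on $r$. In particular $N\ge\sqrt n$, and $g$ is admissible in Lemma~\ref{lem:main} for large $n$. Since $q\log d=O_\eta(d^\eta)$, it suffices to achieve time $n^2\,2^{-g}\poly(B,\log n)$.

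Let $\beta=\max\{10,\,2B+\lceil\log d\rceil+1\}$, so that all inner products have absolute value below $2^\beta$. If $\beta>2^g$, exhaustive search meets the time bound. Assume therefore that $\beta\le2^g$. Divide the $y_j$ into $N$ groups of size $\varphi$. A \emph{strip} consists of one $x_i$ and one group.

\medskip\noindent\emph{Counting modulo $P$.}
Let $P\le2^{K_0g}$. We show how to count, in every strip, the inner products divisible by $P$. Take the encoding $(e,\mu)$ for range $2^{K_0g}$ from Lemma~\ref{lem:enc}. Let $\mathcal A\subseteq\Z_Q^h$ be the set of vectors that decode to a multiple of $P$. Put $\tilde x_i=(e(x_i[t]\bmod P))_{t\in[d]}\in\Z_Q^{dh}$. For a vector $y$ and $w\in\mathcal A$, consider the affine map
\[
(\xi_1,\dots,\xi_d)\longmapsto\sum_{t=1}^d\mu\big(\xi_t,\,e(y[t]\bmod P)\big)-w .
\]
If $P$ divides $\ip{x_i}{y}$, then exactly one of these maps vanishes at $\tilde x_i$. Otherwise none does.

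So the desired counts are the numbers in Lemma~\ref{lem:main}, with $U=[\varphi]\times\mathcal A$. We have $|U|\le2^{Kg}$ and $h\le\log Q^h\le Kg$, as required. Processing the $x_i$ in $\varphi$ batches of size $N$ takes time $\varphi N^2\,2^{Cg}=n^2\,2^{-g}$. Preparing the instances costs $n\,2^{O(Kg)}\poly(B)$, which is smaller by the choice of $\tau'$.

\medskip\noindent\emph{Choosing $P$.}
Call a pair \emph{false} for $P$ if its inner product is a nonzero multiple of $P$. Let $\mathcal P$ be the set of the first $\beta^2$ primes. They are all at most $\beta^3$, and a nonzero inner product is divisible by fewer than $\beta$ of them. Hence, for some $p\in\mathcal P$, replacing $P$ by $\operatorname{lcm}(P,p)$ reduces the number of false pairs by a factor of at least $\beta$. Zero inner products are counted for every modulus, so we find such a $p$ by minimizing the total count.

Start from $P=1$ and repeat this $s$ times, where $s$ is least with $\beta^s\ge2^{(C+2)g}$. At most $n^2\,2^{-(C+2)g}$ false pairs remain. All moduli used here and below are at most $\beta^{3(s+1)}\le2^{K_0g}$.

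\medskip\noindent\emph{Removing the false pairs.}
A strip contains a false pair if and only if, for some $p\in\mathcal P$, its counts for $P$ and for $\operatorname{lcm}(P,p)$ differ. We recompute these strips directly, which takes at most $\varphi n^2\,2^{-(C+2)g}=n^2\,2^{-g}$ inner products. In all other strips the count for $P$ is already correct. Altogether we counted modulo $O(\beta^2\log n)$ moduli.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maxip}]
We first count positive inner products. Let $\varepsilon\in(0,1]$ be chosen below, and put $b=\lceil\varepsilon\log n\rceil$. Expand each coordinate of $y$ into signed digits in base $2^b$, and repeat each coordinate of $x$ with the matching powers of $2^b$. This gives vectors $x',y'$ with $\ip{x'}{y'}=\ip xy$, of dimension $d'\le3\lambda d/\varepsilon$, and with $\|y'\|_1\le E:=d'2^b$.

Let $v_k=\ip{\lfloor x'/2^k\rfloor}{y'}$, with floors taken coordinatewise. Then $v_0=\ip xy$ and $|v_k-2v_{k+1}|\le E$. Also, $|v_k|\le E$ once $k$ exceeds some $k_{\max}=O(\lambda\log n)$. If $v_{k+1}>E$, then $v_k>E$. Hence there is exactly one $k$ with $v_k>E\ge v_{k+1}$ if $v_0>E$, and there is none otherwise. For this $k$ we have $v_k\le3E$ and $v_{k+1}>0$. With brackets denoting indicators,
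\[
[v_0>0]=\sum_{s=1}^{E}[v_0=s]+\sum_{k=0}^{k_{\max}}\ \sum_{s=E+1}^{3E}\ \sum_{s'=1}^{E}[v_k=s\text{ and }v_{k+1}=s'].
\]
For a large enough $M=n^{O(\lambda)}$, the last condition is equivalent to $M(v_k-s)+(v_{k+1}-s')=0$. Every term is thus a Hopcroft instance of dimension $d'+1\le4\lambda d/\varepsilon$ with $O(\log n)$-bit entries. There are $O(n^{2\varepsilon}\log n)$ terms.

Apply Theorem~\ref{thm:hop} with an exponent $\eta'\le1/2$ and its constant $c'\le1$. Define $\varepsilon$ by $4\varepsilon=c'(\varepsilon/(4\lambda d))^{\eta'}$. Then the total time is $O(n^{2-\varepsilon})$, and $\varepsilon\ge(c'/4)^2(4\lambda d)^{-2\eta'}$. Taking $\eta'=\min\{\eta/2,1/2\}$ gives the claimed bound.

To find maxima, replace $x_i$ by $(x_i,1)$ and $y_j$ by $(ny_j,j-1)$. The largest inner product of $x_i$ now reveals a maximizing index. One more coordinate subtracts an individual threshold for each $x_i$, so we can run a binary search for all $i$ at once. This takes $O(\log n)$ counting instances of dimension $d+2$ with entries $n^{O(\lambda)}$.
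\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maxsp}]
We use two results of Bringmann et al.~\cite[Section 4 and Appendix B]{BCFK}. First, for $\ell\ge2$, time $O(m^{k+\ell-3/2})$ suffices. Second, let $s(n)\le n^{1/6}$ be nondecreasing, and suppose that $k$-wise Boolean Maximum and Minimum Inner Product in dimension $\widetilde O(s(n)^4\log^2n)$ take time $O(n^k/s(n))$. Then every problem in $\MaxSP_{k,1}$ and $\MinSP_{k,1}$ takes time $O(m^k/s(m^{1/(k+1)}))$. Both reductions are deterministic.

Take $s(n)=\log^An$. After enumerating $k-2$ of the vectors, we have two lists of some dimension $D\le\log^{4A+3}n$. Let $r=\lceil4(4A+3)\rceil$, and let $q_a$ be the least power of the $a$-th prime above $D^{1/r}$. Then $Q>D$ and $q=O(\log^{1/4}n)$.

For every $v\in\{0,\dots,D\}$, apply Lemma~\ref{lem:main} to the single congruence $\ip xy\equiv v\pmod Q$. Use $d=D$, $g=\lceil\sqrt{\log n}\rceil$, $K=C+1$ and strips of length $|U|=2^{Kg}$. This finds all values taken by the inner product in time $O(Dn^2\,2^{-g})=O(n^2/s(n))$.
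\end{proof}

\subsection{Encoding Large Integers}\label{sec:enc}

\begin{proof}[Proof of Lemma~\ref{lem:enc}]
\emph{Existence.}
We first show that an encoding of size at most $P^{24}$ exists for large $P$. Let $h\ge2$ be the least power of two with $d^h\ge P^3$. Then $d^h\le P^6$, so $Q^h\le P^{24}$. Take the field of degree $h$ from Fact~\ref{fact:gs}, with ring of integers $\mathcal O$ and real embeddings $\iota_1,\dots,\iota_h$. Consider the lattice
\[
\Lambda=\{(d^h\iota_1(\alpha),\iota_2(\alpha),\dots,\iota_h(\alpha)):\alpha\in\mathcal O\}.
\]
Its dual consists of the vectors $(d^{-h}\iota_1(\alpha),\iota_2(\alpha),\dots,\iota_h(\alpha))$ with $\alpha$ in the inverse different. Such an $\alpha\ne0$ has norm at least $\rho^{-h}$ in absolute value. By the AM--GM inequality, every nonzero dual vector has length at least $\sqrt h/(d\rho)$. By Fact~\ref{fact:ban}, the covering radius of $\Lambda$ is at most $\sqrt h\,d\rho/2$.

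For $0\le a<P$, let $\alpha_a\in\mathcal O$ give a lattice point closest to $(d^ha/P,0,\dots,0)$. For large $P$ we obtain
\[
\Big|\iota_1(\alpha_a)-\frac aP\Big|\le\frac{\sqrt h\,d\rho}{2P^3}\le\frac1{8dP^2},
\qquad
\frac1h\sum_{s=1}^h\iota_s(\alpha_a)^2\le\frac4h+\frac{d^2\rho^2}4\le d^2\rho^2 .
\]
For $a,b\in\{0,\dots,P-1\}^d$, put $w(a,b)=\sum_t\alpha_{a_t}\alpha_{b_t}$. The first inequality gives
\[
\Big|\iota_1(w(a,b))-\frac{\ip ab}{P^2}\Big|\le\frac3{8P^2},
\]
so $w(a,b)$ determines $\ip ab$. The second inequality and Cauchy--Schwarz give
\[
\frac1h\sum_{s=1}^h|\iota_s(w(a,b))|\le d^3\rho^2<Q/2 .
\]
Suppose two such elements $w,w'$ agree modulo $Q\mathcal O$. Then the conjugates of the algebraic integer $(w-w')/Q$ have average absolute value below $1$. Its norm is therefore below $1$ in absolute value, and $w=w'$. So we may take $e(a)=\alpha_a\bmod Q\mathcal O$, and let $\mu$ be the multiplication of $\mathcal O/Q\mathcal O\cong\Z_Q^h$.

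\medskip\noindent\emph{Construction.}
We never have to compute the field. Take primes from $[\log P,10\log P]$ in increasing order until their product exceeds $dP^2$. For large $P$ this succeeds by the prime number theorem, and the product is at most $P^3$. Given an encoding for range $p$ for each of these primes, encode $a$ by concatenating the encodings of the residues $a\bmod p$. By the Chinese remainder theorem this is an encoding for range $P$. If the parts have size at most $p^\kappa$, it has size at most $P^{3\kappa}$.

Apply this reduction twice. We then need only encodings of size at most $p^{24}$ for ranges $p=O(\log\log P)$, and these $p$ tend to infinity with $P$. They exist by the first part. Exhaustive search over all pairs $(e,\mu)$ finds each of them, with its decoding table, in time $2^{O(p\log p)}=P^{o(1)}$. The final size is at most $P^{24\cdot3\cdot3}=P^{216}$, and the final decoding table is filled in by Chinese remaindering.
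\end{proof}

\subsection{Swaps}\label{sec:swap}
From now on $N$ and $g$ are as in Lemma~\ref{lem:main}. Since $2^g\ge\log N$, every factor $\log^{O(1)}N$ is $2^{O(g)}$. The constants in exponents of the form $O(g)$ are absolute. In particular, they do not depend on $K$.

Fix a linear map $\chi\colon\F_2^g\to\F_2^{10g}$ such that $\chi(\gamma)$ has at least $2g$ ones for every $\gamma\ne0$. The greedy Gilbert--Varshamov construction finds one in time $2^{O(g)}$.

The \emph{swap action with parameters $(K,w)$} is defined as follows. Let $\Gamma=(\F_2^g)^K$, and let $Z$ be the set of words with $10Kg$ letters of $w$ bits each. An element $\gamma=(\gamma_1,\dots,\gamma_K)$ of $\Gamma$ \emph{marks} the letter positions where $(\chi(\gamma_1),\dots,\chi(\gamma_K))$ is one. For $(z,z',f)\in Z\times Z\times\Gamma$, the map $\sigma_\gamma$ exchanges the marked letters of $z$ and $z'$, and replaces the \emph{flag} $f$ by $f+\gamma$. It has three properties.

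\begin{enumerate}
\item[(S1)] It is a free group action, because $\chi$ is linear and $\gamma$ is added to the flag. Every orbit contains exactly one point with $f=0$.
\item[(S2)] The \emph{type} of $\gamma\ne0$ is $(s,\gamma_s)$, where $s$ is least with $\gamma_s\ne0$. There are at most $K2^g$ types. All elements of one type mark a common set of $2g$ positions.
\item[(S3)] The \emph{type} of a pair $\gamma\ne\gamma'$ is $(s,\gamma_s,\gamma'_s)$, where $s$ is least with $\gamma_s\ne\gamma'_s$. There are at most $K2^{2g}$ types. The type determines $2g$ letters of $(z,z')$ that occur neither in the first word of $\sigma_\gamma(z,z',f)$ nor in the second word of $\sigma_{\gamma'}(z,z',f)$.
\end{enumerate}

For (S3), note that $\chi(\gamma_s)$ and $\chi(\gamma'_s)$ differ in at least $2g$ positions. At each such position the two words contain the same one of the two available letters, and the type tells which.

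\subsection{Summing a Product of Arrays}
The next lemma evaluates a sum in nearly the time needed to write its output.

\begin{lemma}\label{lem:sum}
For all $m,K\ge1$ there is an integer $t(m,K)\ge K$ with the following property. Let $\Omega=\Omega_0\times W_1\times\dots\times W_m$, where $|\Omega|\le N^2$ and $W_a=\{0,1\}^{t(m,K)g}$. Let $|V|=2^{Kg}$ and $M\le N$. Given arrays $F_1,\dots,F_m\colon\Omega\times V\to\Z_M$ such that $F_a$ ignores $W_a$, the array
\[
\omega\longmapsto\sum_{v\in V}\prod_{a=1}^mF_a(\omega,v)
\]
can be computed in time $|\Omega|\,2^{O(mg)}$.
\end{lemma}

\begin{proof}
An array on $\Omega\times V$ that ignores at least $\log|V|$ bits has at most $|\Omega|$ stored entries. Every array below satisfies this bound for the instance in which it is used. So writing it down, shrinking its block or changing coordinates costs $|\Omega|\,2^{O(g)}$.

For $m=1$, take $t(1,K)=K$ and add up the stored entries. For $m=2$, take $t(2,K)=10K$. Each point of $\Omega_0$ then gives a matrix product of shape $2^{10Kg}\times2^{Kg}\times2^{10Kg}$, and Fact~\ref{fact:mm} applies.

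Let $m\ge3$, and put
\[
K'=t(m-1,K),\qquad w=t(m-1,K+K'),\qquad t(m,K)=10K'(w+1).
\]
Take the swap action with parameters $(K',w)$. Inside $W_2$, set aside bits for the word $z$ and a separate reserve of $10K'g$ bits. Inside $W_3$, set aside bits for the word $z'$, for the flag, and for a separate reserve of $K'g$ bits. Then $\Gamma$ acts on $\Omega\times V$, and
\begin{equation}\label{eq:swap}
F_1F_2=F^*-\sum_{\gamma\ne0}(F_1F_2)\circ\sigma_\gamma,
\qquad\text{where}\quad
F^*=\sum_{\gamma\in\Gamma}(F_1F_2)\circ\sigma_\gamma .
\end{equation}
We substitute this into the sum and treat the two parts separately.

\medskip\noindent\emph{The invariant part.}
By (S1), we can describe $(z,z',f)$ by its orbit and an element of $\Gamma$. In these coordinates, $F^*$ is the sum of $F_1F_2$ over the $\Gamma$-coordinate. Here $F_1$ ignores $W_1$, and $F_2$ ignores the reserve of $W_2$. So $F^*$ is computed by the case $m=2$, with output size $|\Omega||V|/|\Gamma|\le|\Omega|$.

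The array $F^*$ ignores the $\Gamma$-coordinate, which has $K'g$ bits. The array $F_3$ ignores the reserve of $W_3$, and $F_a$ ignores $W_a$ for $a\ge4$. Thus $\sum_vF^*F_3\cdots F_m$ is an instance with parameters $(m-1,K)$.

\medskip\noindent\emph{The swapped part.}
Fix a type as in (S2), and let $Y$ be its set of $2g$ marked positions. We sum over all $\gamma$ of this type at once by making $\gamma$ a further summation variable. On $\Omega\times(V\times\Gamma)$, define
\[
F'=F_1\circ\sigma_\gamma\qquad\text{and}\qquad F''=(F_2\circ\sigma_\gamma)\cdot F_3
\]
when $\gamma$ has the given type, and let both be zero otherwise.

The array $F'$ ignores $W_1$. Since $F_2$ ignores $z$, the array $F_2\circ\sigma_\gamma$ ignores the letters of $z'$ at the marked positions. The array $F_3$ ignores all of $z'$. Hence $F''$ ignores the letters of $z'$ in $Y$, which comprise at least $wg$ bits. Thus $\sum_{v,\gamma}F'F''F_4\cdots F_m$ is an instance with parameters $(m-1,K+K')$ on the same set $\Omega$.

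\medskip
Since $K'\le\log N\le2^g$, we have produced at most $1+K'2^g=2^{O(g)}$ instances with $m-1$ arrays. The time bound follows by induction.
\end{proof}

\subsection{Rank Reduction}
We next shorten inner products. The decomposition introduces few arrays, and each of them is highly compressed.

\begin{lemma}\label{lem:rank}
Let $K\ge1$, $G=Kg$ and $R\ge2$. There are sets $\I,\J$, each consisting of all bit strings of some length $O(K^2(g+\log R))$, and at most $3K2^{2g}\lceil(\log R)/g\rceil$ partitions $\Pi_b$ of $\I\times\J$ into classes of size $2^G$, with the following property. For all families $X=(X_i)_{i\in\I}$ and $Y=(Y_j)_{j\in\J}$ of vectors in $\Z^R$,
\begin{equation}\label{eq:rank}
\ip{X_i}{Y_j}=\ip{X'_{ij}}{Y'_{ij}}+\sum_bH_b(i,j).
\end{equation}
Here $X'_{ij}$ and $Y'_{ij}$ have dimension $2^{G+1}$, and are integer linear functions of $X$ and of $Y$, respectively. Each $H_b(i,j)$ is an integer bilinear form in $(X,Y)$ that depends only on the class of $(i,j)$ in $\Pi_b$. All partitions and coefficients can be computed in time $\poly(|\I|,|\J|,R)$.
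\end{lemma}

\begin{proof}
\emph{One round.}
We first reduce the dimension from $R$ to at most $R/2^g+2^G$. Take the swap action with parameters $(2K,K)$. View a point $p=(z,z',f)$ as the row index $(z,f)$ together with the column index $z'$. These indices have $O(K^2g)$ bits. Write $i_\gamma(p)$ and $j_\gamma(p)$ for the row and column index of $\sigma_\gamma(p)$.

Identify $\Gamma$ with $\F^2$, where $\F$ is the field with $2^G$ elements. Choose a set $\mathcal M\subseteq\F$ of $2^g$ slopes. For $\kappa\in\mathcal M$, let $\Gamma_\kappa=\{(\theta,\kappa\theta):\theta\in\F\}$. After padding with zeros, index the coordinates of the vectors by triples
\[
(s,\kappa,\theta)\in[R_0]\times\mathcal M\times\F^\times,
\qquad R_0=\Big\lceil\frac{R}{2^g(2^G-1)}\Big\rceil .
\]
For $s\in[R_0]$ and $\nu\in\F^\times$, write $\gamma(\kappa,\theta,\nu)=(\theta\nu,\kappa\theta\nu)$ and define
\[
X'_p[s,\nu]=-\sum_{\kappa,\theta}X_{i_{\gamma(\kappa,\theta,\nu)}(p)}[s,\kappa,\theta],
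\qquad
Y'_p[s,\nu]=\sum_{\kappa,\theta}Y_{j_{\gamma(\kappa,\theta,\nu)}(p)}[s,\kappa,\theta].
\]
The new dimension is $R_0(2^G-1)\le R/2^g+2^G$.

Expand $-\ip{X'_p}{Y'_p}$ into products. Call a product \emph{diagonal} if both factors come from the same $(\kappa,\theta)$, and a \emph{cross term} otherwise. As $\nu$ ranges over $\F^\times$, the element $\gamma(\kappa,\theta,\nu)$ ranges over $\Gamma_\kappa\setminus\{0\}$. The original inner product at $p$ supplies exactly the missing terms with $\gamma=0$. Therefore
\[
\ip{X_{i_0(p)}}{Y_{j_0(p)}}-\ip{X'_p}{Y'_p}
=\sum_{\kappa\in\mathcal M}\Big(\sum_{\gamma\in\Gamma_\kappa}\sum_{s,\theta}X_{i_\gamma(p)}[s,\kappa,\theta]\,Y_{j_\gamma(p)}[s,\kappa,\theta]\Big)+\text{cross terms}.
\]
The bracket for $\kappa$ is constant on the orbits of $\Gamma_\kappa$. These have size $2^G$ by (S1).

For fixed $\nu$, distinct pairs $(\kappa,\theta)$ give distinct group elements. So every cross term has the form $X_{i_\gamma(p)}[\cdot]\,Y_{j_{\gamma'}(p)}[\cdot]$ with $\gamma\ne\gamma'$. Group the cross terms by the type of $(\gamma,\gamma')$. By (S3), the sum over one type ignores $2g$ letters of $K$ bits, and hence at least $G$ bits. One round thus uses at most $2^g+2K2^{2g}\le3K2^{2g}$ partitions.

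\medskip\noindent\emph{Iteration.}
Let $\I$ and $\J$ be products of $\lceil(\log R)/g\rceil$ copies of the row set and the column set above. Apply one round to the first factors, for every value of the remaining factors. Once the first row and column factors are fixed, the new $X$-vectors are indexed by the remaining row factors, and the new $Y$-vectors by the remaining column factors. So we can apply the next round to the second factors, and so on.

The arrays $H_b$ of a round are constant on classes within that round's factors, when all other factors are fixed. This defines the partitions of $\I\times\J$. As $g\ge2$, the final dimension is at most
\[
1+2^G(1+2^{-g}+2^{-2g}+\cdots)\le2^{G+1},
\]
and we pad to equality. The formulas above give all coefficients in polynomial time.
\end{proof}

\subsection{Removing the Primes}\label{sec:primes}
The last ingredient is the low-rank representation for a single prime. For $x,\nu\in\mathbb N^D$, write $|\nu|=\sum_t\nu_t$ and $\binom x\nu=\prod_t\binom{x_t}{\nu_t}$.

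\begin{lemma}\label{lem:padic}
Let $q$ be a power of a prime $p$, let $A\ge1$, and put $\Delta=q(A+h)$. Let $L\colon\Z^D\to\Z^h$ be an affine map with nonnegative integer coefficients, and let $E(x)$ be the indicator of $L(x)\equiv0\pmod q$. Then, for all $x\in\mathbb N^D$,
\[
E(x)\equiv\sum_{|\nu|<\Delta}\binom x\nu Y[\nu]\pmod{p^A},
\qquad\text{where}\quad
Y[\nu]=\sum_{\nu'\le\nu}(-1)^{|\nu|-|\nu'|}\binom{\nu}{\nu'}E(\nu').
\]
\end{lemma}

\begin{proof}
Let $T$ be the shift operator on functions $\Z\to\Z$. Since $(T-1)^q\equiv T^q-1\pmod p$, the operator $(T-1)^q$ maps every $q$-periodic integer function to $p$ times another such function. Hence the Newton expansion
\[
[q\mid z]=\sum_{k\ge0}c_k\binom zk\qquad(z\in\mathbb N)
\]
has $c_k$ divisible by $p^{\lfloor k/q\rfloor}$.

Multiply the expansions for the $h$ coordinates of $L(x)$. A term of total degree at least $\Delta$ is divisible by $p^{\Delta/q-h}=p^A$. So on $\mathbb N^D$, the function $E$ is congruent modulo $p^A$ to an integer-valued polynomial of degree less than $\Delta$. The coefficients of this polynomial in the basis $\binom x\nu$ are its finite differences at the origin. Modulo $p^A$ they equal the finite differences of $E$, which are the numbers $Y[\nu]$.
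\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Enlarge $U$ to size $2^{Kg}$ by adding maps that never vanish. Let $E_a(i,j,u)$ be the indicator of $L_{j,u}(x_i)\equiv0\pmod{q_a}$, so that $S=\sum_uE_1\cdots E_r$. Regard $i$ and $j$ as bit strings. Assign to each $a\in[r]$ its own $\lfloor(\log N)/r\rfloor$ bits of $i$ and as many bits of $j$, and call these \emph{region $a$}. Define
\[
T_0(K')=\max_{m\le2r}t(m,K'),\qquad
T_a(K')=\max\big\{T_{a-1}(K'),\ T_{a-1}\big(K'+T_{a-1}(K')+1\big)\big\}.
\]
Note that $T_a(K')\ge K'$.

A \emph{task of level $a$ and width $K'\ge K$} consists of a set $V=U\times V'$ of size $2^{K'g}$ and a collection $\mathcal F$ of at most $2(r-a)$ arrays $[N]^2\times V\to\{0,1\}$. These arrays must ignore disjoint blocks of $T_a(K')g$ bits, located in regions $a+1,\dots,r$. The \emph{value} of the task is the integer array
\[
(i,j)\longmapsto\sum_{v=(u,v')\in V}\ \prod_{F\in\mathcal F}F(i,j,v)\ \prod_{b\le a}E_b(i,j,u).
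\]
Its entries lie in $\{0,\dots,|V|\}$. The desired array $S$ is the value of a task of level $r$ and width $K$. A task of level $0$ is solved by Lemma~\ref{lem:sum} with $M=2|V|$, after changing coordinates on the blocks.

We now reduce a task of level $a\ge1$ to $2^{O(g)}$ tasks of level $a-1$. Let $p$ be the $a$-th prime and $A=K'g+1$. As $p^A>|V|$, it suffices to find the value modulo $p^A$.

\medskip\noindent\emph{Step 1: Low rank.}
Represent all residues by nonnegative integers. Lemma~\ref{lem:padic} gives vectors $X_i$ and $Y_{j,u}$ with
\[
E_a(i,j,u)\equiv\ip{X_i}{Y_{j,u}}\pmod{p^A}.
\]
Here $Kg\le\Delta\le3qK'g$ and $D\le d\Delta$. Their dimension is therefore at most
\[
R:=\binom{D+\Delta}{\Delta}\le(3(d+1))^{\Delta}.
\]
Each vector can be computed modulo $p^A$ in time $\poly(R,\log N)$.

\medskip\noindent\emph{Step 2: Reducing the rank.}
Let $G=T_{a-1}(K')g$, and take $\I,\J$ from Lemma~\ref{lem:rank}. Write $i=(i_0,i_1)$ and $j=(j_0,j_1)$, where $i_0\in\I$ and $j_0\in\J$ lie in region $a$. Apply~\eqref{eq:rank} for every $(i_1,j_1,u)$. This gives
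\begin{equation}\label{eq:decomp}
E_a(i,j,u)\equiv\sum_{s=1}^{2^{G+1}}X'(i,j_0,s)\,Y'(i_0,j,u,s)+\sum_bH_b(i,j,u)\pmod{p^A},
\end{equation}
where each $H_b$ ignores a block of $G$ bits located at $(i_0,j_0)$.

Let us check that everything fits. Only finitely many widths occur in the recursion, and they depend only on $r$ and $K$. Hence $R$, $|\I|$, $|\J|$, $|V|$, $p^A$ and the sizes of all blocks are $2^{O_{r,K}(qg\log d)}$. By choosing $\tau$ large, we make them at most $N^\xi$ for as small a constant $\xi=\xi(r)>0$ as we like. In particular, $i_0$ and $j_0$ fill at most half of their parts of region $a$, and the blocks chosen below fit into the other halves. Moreover, all of $X$, $Y$, $X'$ and $Y'$ can be computed in time $N^{1+O(\xi)}\le N^2$.

To compute $H_b$, fix a class of $\Pi_b$. On this class, $H_b$ is one fixed bilinear form, evaluated at $(X_{(i_0,i_1)})_{i_0}$ and $(Y_{(j_0,j_1),u})_{j_0}$. Its values for all $(i_1,j_1,u)$ form a matrix product of shape
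\[
\frac N{|\I|}\times|\I|R\times\frac{N|U|}{|\J|}.
\]
We cut this product into square output blocks and use Fact~\ref{fact:mm}. Summed over the $|\I||\J|/2^G$ classes, the time is $N^2|U|\,2^{-G}\log^{O(1)}N\le N^2\,2^{O(g)}$.

\medskip\noindent\emph{Step 3: Splitting into bits.}
Reduce all entries of $X'$, $Y'$ and $H_b$ to $\{0,\dots,p^A-1\}$ and write them in binary, using at most $\log N$ bits. Substitute~\eqref{eq:decomp} for $E_a$ in the task. Modulo $p^A$, the value becomes a linear combination of sums of two kinds, with powers of two as coefficients.

\begin{itemize}
\item In the first kind, $E_a$ is replaced by one bit of some $H_b$. This is a $0/1$ array that ignores $T_{a-1}(K')g$ bits in region $a$. Adding it to $\mathcal F$ gives a task of level $a-1$ and width $K'$.

\item In the second kind, $E_a$ is replaced by the sum over $s$ of one bit of $X'$ times one bit of $Y'$. We make $s$ part of the summation variable, padding its range with zeros to size $2^{G+g}$. The width becomes $K''=K'+T_{a-1}(K')+1$. The bit of $X'$ is independent of $j_1$, and the bit of $Y'$ is independent of $i_1$. So they ignore disjoint blocks of $T_{a-1}(K'')g$ bits in region $a$. Adding both to $\mathcal F$ gives a task of level $a-1$ and width $K''$.
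\end{itemize}

In both cases the old arrays have large enough blocks, by the definition of $T_a$. Every array of a new task ignores at least as many bits as the new summation variable has, and so has at most $N^2$ stored entries. We compute the values of the new tasks recursively, as exact integers, and combine them modulo $p^A$.

\medskip\noindent\emph{Running time.}
Both $G/g$ and $\log R$ are at most $\log N\le2^g$. So Lemma~\ref{lem:rank} produces $2^{O(g)}$ arrays $H_b$, and each task creates $2^{O(g)}$ new tasks in time $N^2\,2^{O(g)}$. The recursion has depth $r$, and each task of level $0$ costs $N^2\,2^{O(rg)}$. The total time is $N^2\,2^{O(rg)}$, with an absolute constant in the exponent. This proves the lemma with $C=O(r)$.
\end{proof}

\appendix
\section{Geometric Problems and Polynomial Objectives}\label{app:geo}

\begin{proof}[Proof of Corollary~\ref{cor:geo}]
We have
\[
\|x-y\|^2=\ip{(\|x\|^2,-2x,1)}{(1,y,\|y\|^2)}.
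\]
So nearest and farthest neighbors are instances of Theorem~\ref{thm:maxip} in dimension $d+2$, with entries $n^{O(\lambda)}$. Subtracting the squared radius from the first coordinate turns membership in a ball into the sign of an inner product. A halfspace needs one additional coordinate for its offset. As all values are integers, closed ranges are handled by shifting the threshold by one.

For minimum spanning trees, run Bor\r{u}vka's algorithm, discarding any selected edge that closes a cycle. In each of its $O(\log n)$ phases we need, for every point, a nearest point in another component. Number the components in binary. For each bit, color the points by that bit and compute bichromatic nearest neighbors in both directions. Any two components differ in some bit, so the best answer over all bits is the required point. This uses $O(\log^2n)$ calls in total, with lists padded by repetition.

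For a polynomial objective, enumerate $x_3,\dots,x_k$. Each monomial of $f$ at each coordinate is then a function of $x_1$ times a function of $x_2$. The objective is thus an inner product of dimension $O_f(d)$ with entries $n^{O_f(\lambda)}$. Negating $f$ handles minimization. In all cases, lowering $c$ by a constant factor absorbs the changes in $d$ and $\lambda$ and the logarithmic overhead.
\end{proof}

\end{document}
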